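# On order by disorder in the kagome and pyrochlore antiferromagnets, with an application to the specific heat

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground states of the classical kagome and pyrochlore antiferromagnets form singular sets whose dimension is proportional to the volume. In 1992, Chalker, Holdsworth and Shender predicted that thermal fluctuations select the coplanar ground states of the kagome Heisenberg model and lower its specific heat to $11/12$. Moessner and Chalker then proposed a selection criterion for $n$-component spins on both lattices. We prove the first prediction, and the criterion in every non-marginal case. We also obtain the leading term of the free energy in all cases, including the marginal ones, with bounds that are uniform in the volume. The proofs rest on the coarea formula. We twist the Gibbs measure by products of local Jacobians in three lattice directions and combine the resulting estimates.

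## 1 Introduction

A Gibbs measure with density proportional to $\exp[-U/\varepsilon]$ concentrates on the minimizers of $U$ as $\varepsilon\to0$, but it need not charge all of them. In magnetism this entropic selection is called *order by disorder* [17, 10]. Its best known example is the nearest-neighbour Heisenberg antiferromagnet on the kagome lattice. There $U=\|F\|^2$, where $F$ lists the total spins of the triangles, and the dimension of $F^{-1}(0)$ grows like the number of sites.

Chalker, Holdsworth and Shender [5] observed that one sixth of the modes around a coplanar ground state have a quartic energy. They predicted that coplanar states are selected, that out-of-plane fluctuations have size $\varepsilon^{1/4}$, and that the specific heat per spin tends to $11/12$. Moessner and Chalker [15] extended the power counting to $n$-component spins on lattices of corner-sharing simplices. On the pyrochlore lattice they predicted collinear selection for $n=2$, and on both lattices no selection for larger $n$. Numerical evidence is given in [13, 15, 6]. The finer structure of the kagome model at low temperature is still debated [11, 6, 9].

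To our knowledge, none of these predictions has been proved. An expansion around coplanar states bounds the partition function only from below. It does not exclude that other singularities of $F^{-1}(0)$ carry more weight, and it does not control the quartic form, which has many flat directions. The closest rigorous results on thermal selection [2, 3] combine a Gaussian approximation with chessboard estimates, in models whose degeneracy is not extensive. In the present models the Gaussian approximation diverges at the states that should be selected.

We start from an idea of De Bortoli and Desolneux [7]. For a potential $\|F\|^2$, they integrate over the level sets of $F$ with the coarea formula. They observe that twisting the Gibbs measure by the Jacobian $\mathrm JF$ leaves only the Hausdorff measure of these sets. Their theorem, like that of Hwang [14], concerns a fixed dimension and a non-degenerate zero set, so it does not apply here. We use the twist locally instead. We add the spins a few at a time, as in the layer-by-layer construction of ground states in [15]. The relevant level sets are then round spheres, whose measure is controlled however singular $F^{-1}(0)$ may be. The lattice can be swept in three directions, and the three twists can be chosen so that their product is bounded from below. Hölder's inequality, used in the manner of Loomis–Whitney inequalities, then removes them.

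We make three contributions.

(i) We prove coplanar selection for Heisenberg spins on the kagome lattice and collinear selection for XY spins on the pyrochlore lattice, with the scale $\varepsilon^{1/4}$. We prove that there is no such selection for $n\ge5$ and $n\ge4$ respectively.

(ii) We determine the leading term of the free energy in all these cases and in the two marginal ones.

(iii) For the kagome Heisenberg model we show that the next term converges. This gives the value $11/12$ in both orders of the limits $\varepsilon\to0$ and infinite volume.

Section 2 states the main results and Section 3 applies them to the specific heat. Section 4 contains the proofs. Three elementary lemmas and the standard facts that we use are in the appendices.

## Notation

We view the *sites* of the kagome lattice as the edges of the unit triangular lattice, and its *simplices* as the triangles of that lattice, as in the spin folding picture of [16]. The sites of the pyrochlore lattice are the edges of the diamond lattice, and a simplex is the set of four edges at a vertex. Every site lies in two simplices, and every simplex has $q=3$ or $q=4$ sites.

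Each site $i$ carries a spin $S_i\in\mathbb S^{n-1}$. We write $\sigma$ for any product of uniform probability measures on $\mathbb S^{n-1}$. For a finite set $\Lambda$ of simplices, let
$$F_t=\sum_{i\in t}S_i,\qquad U_\Lambda=\sum_{t\in\Lambda}|F_t|^2,\qquad Z_\Lambda(\varepsilon)=\int e^{-U_\Lambda/\varepsilon}\,d\sigma .$$
Up to an additive constant, $U_\Lambda=2\sum_{i\sim j}\langle S_i,S_j\rangle$. Let $\Lambda_L$ consist of the simplices in a lattice triangle of side $L$ (kagome) or in a cube of side $L$ (pyrochlore), and let $N_L$ be its number of sites. We abbreviate $U_L=U_{\Lambda_L}$ and $Z_L=Z_{\Lambda_L}$. The pressure is $f(\varepsilon)=\lim_L N_L^{-1}\log Z_L(\varepsilon)$. We denote by $\mathscr G_\varepsilon$ the set of translation-invariant Gibbs states at temperature $\varepsilon$, and by $\pi[\varphi]$ the integral of $\varphi$ against $\pi$.

We measure local order at *hinges*. A kagome hinge is a site $g$, and
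$$\chi_g=\max|S_g\wedge S_j\wedge S_k|,$$
where $j$ ranges over one of the triangles containing $g$ and $k$ over the other. A pyrochlore hinge is a pair $g=\{i,j\}$ of sites of one simplex, and $\chi_g=|S_i\wedge S_j|$. A *ground state* is a configuration in which every $F_t$ vanishes. It is coplanar (kagome) or collinear (pyrochlore) if and only if every $\chi_g$ vanishes.

Throughout, $\varepsilon\in(0,1]$ and
$$\delta=\varepsilon^{1/2},\qquad \bar\chi_g=\chi_g+\delta\in[\delta,2],\qquad y_g=\log(\bar\chi_g/\varepsilon^{1/4}).$$
The positive constants $c,C$ depend only on the lattice and on $n$.

## 2 Low temperature limit theorems

We work under the following assumption.

**H1.** *Either the lattice is kagome, $n\ge3$ and $m=n-2$, or it is pyrochlore, $n\ge2$ and $m=n-1$.*

Thus $m$ counts the spin directions transverse to a coplanar or collinear state. Define $\lambda$ as follows.

| | $m=1$ | $m\ge2$ |
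|---|---|---|
| kagome | $11/12$ | $n/3$ |
| pyrochlore | $3/8$ | $n/4$ |

**Theorem 1.** *Assume H1. For all $L\ge1$ and $\varepsilon\in(0,1]$,*
$$|N_L^{-1}\log Z_L(\varepsilon)-\lambda\log\varepsilon|\le C\,\mathcal E_L(\varepsilon),\qquad \mathcal E_L(\varepsilon)=1+\frac{\log(1/\varepsilon)}L+\mathbb 1_{m=2}\log\log(3/\varepsilon).$$

**Theorem 2.** *Assume H1 and $m\ne2$. Let $\varepsilon\in(0,1]$ and $\pi\in\mathscr G_\varepsilon$. Then $\pi[|F_t|^2]\le C\varepsilon$ for every simplex $t$. In addition, for every hinge $g$,*
$$\pi[|y_g|]\le C\quad\text{if } m=1,\qquad\qquad \pi[\log(2/\bar\chi_g)]\le C\quad\text{if } m\ge3 .$$

Both theorems are proved in Section 4.1. Here is the mechanism for $m=1$. Hinges come in triples $g_1,g_2,g_3$. The sweep in direction $j$ shows that the Gibbs measure can absorb a factor $\exp[\max(y_{g_j},-y_{g_{j+1}})]$ for each triple. The three exponents add up to $\frac12\sum_j|y_{g_j}+y_{g_{j+1}}|$. Since the cycle is odd, this sum dominates every $|y_{g_j}|$.

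**Corollary 3.** *Assume H1. Let $\pi_0$ be a weak limit of states $\pi_k\in\mathscr G_{\varepsilon_k}$ with $\varepsilon_k\to0$.*

*(a) If $m=1$, then $\pi_0$ is carried by the coplanar (kagome) or collinear (pyrochlore) ground states.*

*(b) If $m\ge3$, then $\pi_0$ is carried by the ground states in which no $\chi_g$ vanishes.*

*Proof.* Theorem 2 gives $\pi_0[|F_t|^2]=0$. Let $\eta\in(0,1)$ and apply Markov's inequality. If $m=1$ we get $\pi_k(\chi_g>\eta)\to0$, so $\pi_0(\chi_g>\eta)=0$. If $m\ge3$ we get $\pi_0(\chi_g<\eta)\le C/\log(2/\eta)$. Let $\eta\to0$. ∎

For the kagome Heisenberg model, the bounded remainder in Theorem 1 has a limit.

**Theorem 4.** *On the kagome lattice with $n=3$, $f(\varepsilon)-\frac{11}{12}\log\varepsilon$ converges to a finite limit as $\varepsilon\to0$.*

The proof is in Section 4.2. We comment on the scope of these statements.

(a) For $m=1$, Theorem 2 is two-sided: $\varepsilon^{-1/4}\bar\chi_g$ is tight in $(0,+\infty)$. Hence the exponent $1/4$ is exact.

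(b) The marginal case $m=2$ includes the Heisenberg pyrochlore model. Theorem 1 shows that its exponent $\lambda$ has no anomalous correction. We do not decide whether selection occurs in this case. Simulations indicate that it does not [13, 15].

(c) Corollary 3 concerns the limit $\varepsilon\to0$. It does not assert long-range order at positive temperature, and it does not identify the law of the selected coplanar state, which is the subject of [11, 6, 9].

## 3 Application to the specific heat

### 3.1 Finite clusters

The specific heat of $\Lambda_L$ is $c_L(\varepsilon)=\operatorname{Var}(U_L)/(N_L\varepsilon^2)$, the variance being taken under $Z_L^{-1}e^{-U_L/\varepsilon}\sigma$.

**Proposition 5.** *Assume H1. Then $c_L(0^+)$ exists and $|c_L(0^+)-\lambda|\le C/L$.*

*Proof.* The function $U_L$ is analytic, non-negative and not identically zero on a compact connected analytic manifold, and it has a zero. By the asymptotics of analytic Laplace integrals [1, Chapter 7], $Z_L(\varepsilon)\sim A\varepsilon^{\lambda_L}\log(1/\varepsilon)^k$ for some $A,\lambda_L>0$ and some integer $k\ge0$. The Laplace transform of $U_L/\varepsilon$ at $s>-1$ is $Z_L(\varepsilon/(1+s))/Z_L(\varepsilon)$, which tends to $(1+s)^{-\lambda_L}$. The moments of $U_L/\varepsilon$ therefore converge to those of a Gamma law, and $c_L(0^+)=\lambda_L/N_L$. Divide the bound of Theorem 1 by $\log(1/\varepsilon)$ and let $\varepsilon\to0$. ∎

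### 3.2 The infinite kagome lattice

For $\pi\in\mathscr G_\varepsilon$, let $e(\pi)=\lim_L\pi[U_L]/N_L$ be the energy per site.

**Proposition 6.** *On the kagome lattice with $n=3$, $e(\pi)/\varepsilon\to11/12$ as $\varepsilon\to0$, uniformly in $\pi\in\mathscr G_\varepsilon$.*

*Proof.* Fix $s>0$. Inequality (B.2) with $\Phi=(1-1/s)U_L/\varepsilon$ gives
$$(1-1/s)\,e(\pi)/\varepsilon\le f(s\varepsilon)-f(\varepsilon).$$
By Theorem 4, the right-hand side tends to $\frac{11}{12}\log s$. Let $s\to1$ from above and from below. ∎

## 4 Proofs

### 4.1 Proof of Theorems 1 and 2

#### 4.1.1 Three sweeps of the lattice

A *step* $\mathsf s$ specifies some *new* sites, the simplices that it *uses*, and a first and a second hinge. The other sites of the used simplices are called *old*. We write $U_{\mathsf s}$ for the sum of $|F_t|^2$ over the used simplices. To each *base* simplex $t$ we attach three hinges $g_j(t)$ and three steps $(t,j)$, with $j\in\mathbb Z/3\mathbb Z$. The hinges of $(t,j)$ are $g_j(t)$ and $g_{j+1}(t)$, in this order.

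*Kagome.* Let $e_1,e_2$ be unit lattice vectors at angle $2\pi/3$. For a vertex $x$, put $x^+=x+e_1+e_2$ and consider the sites
$$v=[x,x+e_1],\qquad u=[x,x+e_2],\qquad w=[x,x^+],$$
$$p=[x+e_1,x^+],\qquad p'=[x+e_2,x^+],\qquad r=[x-e_2,x].$$
Let $t(x)=\{v,w,p\}$ and $t'(x)=\{u,w,p'\}$. The triangle $t'(x-e_2)$ contains $v$ and $r$. The base simplices are the $t(x)$, with $(g_1,g_2,g_3)=(w,v,p)$. The step $(t(x),1)$ has new sites $w,p,p'$ and uses $t(x)$, $t'(x)$ and $t'(x-e_2)$. Its *height* is $\langle x,e_1+e_2\rangle$. The sweeps $j=2,3$ are the images of the sweep $j=1$ under the rotations of order three about the centre of a base triangle.

*Pyrochlore.* The edges at a vertex of the diamond lattice point along $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$, or along the four opposite vectors. Every simplex $t$ is a base. Let $g_j(t)$ be the pair of edges along which the $j$-th coordinate increases. The step $(t,j)$ has these two sites as new sites and uses only $t$. Its height is the $j$-th coordinate of the vertex. Note that $g_j(t)$ and $g_{j+1}(t)$ share exactly one site.

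On both lattices, the following holds for each fixed $j$.

**(S)** *Every site is new in exactly one step, and every simplex is used by at most two steps. Every old site of a step is new in a step of smaller height.*

Moreover, the values of $\chi$ at the two hinges of a step depend only on its old and new spins.

#### 4.1.2 The coarea estimate for one step

Let $P=2n$ on the kagome lattice and $P=n$ on the pyrochlore lattice. In the next two lemmas we fix a step $\mathsf s$ with hinges $g,g'$, together with arbitrary values of its old spins. Integrals are over the new spins.

**Lemma 7.** *Let $0<\rho\le b$. Let $\Omega$ be the set where $\chi_{g'}\le b$ and $|F_t|\le\rho$ for all the used simplices. Then*
$$\sigma(\Omega)\le C\rho^{P-1}b^m,\qquad\int_\Omega\chi_g\,d\sigma\le C\rho^Pb^{m-1}.$$

*Proof.* Since $\chi\le1$, we may assume that $\rho\le1/100$, $b\le1$ and $\Omega\neq\emptyset$. We will use that a round $k$-sphere of any radius meets a ball of radius $b$ in a set of $\mathcal H^k$-measure at most $Cb^k$.

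(a) *Kagome.* In a triangle with $|F_t|\le\rho$, two distinct sites satisfy $\big||S_i+S_j|-1\big|\le\rho$. Hence
$$|\langle S_i,S_j\rangle+1/2|\le2\rho.\tag{1}$$
In particular $|S_v\wedge S_r|\ge1/2$. On $\Omega$ we have $|S_v\wedge S_r\wedge S_w|\le b$, so $S_w$ belongs to
$$B=\{\xi\in\mathbb S^{n-1}:\ |\langle S_v,\xi\rangle+1/2|\le2\rho,\ \operatorname{dist}(\xi,\operatorname{span}(S_v,S_r))\le2b\}.$$
Write $\xi=sS_v+(1-s^2)^{1/2}\xi'$, with $\xi'$ in the unit sphere of $S_v^\perp$. On $B$, the number $s$ lies in an interval of length $4\rho$, and $\xi'$ is within $Cb$ of one of two antipodal points. Thus $\sigma(B)\le C\rho b^{n-2}$, and $B$ is covered by two balls of radius $Cb$. Given $S_w$, each of $S_p,S_{p'}$ is confined to a set of measure at most $C\rho^{n-1}$. This proves the first bound.

The map $G(\xi)=(\langle S_u,\xi\rangle,\langle S_v,\xi\rangle)$ on $\mathbb S^{n-1}$ has Jacobian $\mathrm JG(\xi)=|S_u\wedge S_v\wedge\xi|$. Either $\mathrm JG$ vanishes identically, or almost every non-empty level set of $G$ is a round $(n-3)$-sphere. By (1), $G(S_w)$ lies in a fixed square $Q$ of side $4\rho$. The coarea formula (B.1) gives
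$$\int_{B\cap G^{-1}(Q)}\mathrm JG\,d\sigma\le C\rho^2b^{n-3}.$$
Substituting $S_p=F_{t(x)}-S_v-S_w$ and $S_{p'}=F_{t'(x)}-S_u-S_w$ shows that $\chi_w\le\mathrm JG(S_w)+2\rho$ on $\Omega$. Hence $\int_\Omega\chi_w\,d\sigma\le C\rho^{2n}b^{n-3}+2\rho\,\sigma(\Omega)$, which gives the second bound.

(b) *Pyrochlore.* Let $\xi,\xi'$ be the new spins, with $\xi$ at the site common to $g$ and $g'$. The other site of $g'$ is old. Thus $\chi_{g'}\le b$ confines $\xi$ to two fixed balls of radius $Cb$. Given $\xi$, the spin $\xi'$ is confined to a set of measure at most $C\rho^{n-1}$. This proves the first bound.

For $G(\xi,\xi')=\xi+\xi'$ we have $\mathrm DG\,\mathrm DG^\top=2\,\mathrm{Id}-\xi\xi^\top-\xi'\xi'^\top$, and so $\mathrm JG=2^{(n-2)/2}\chi_g$. Almost every non-empty level set of $G$ is a round $(n-2)$-sphere, and it meets $\Omega$ in measure at most $Cb^{n-2}$. Since $G(\Omega)$ lies in a ball of radius $\rho$, (B.1) gives the second bound. ∎

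We now choose the twist. For $\kappa\in(0,1]$, set
$$\Psi_{\mathsf s}=\begin{cases}(e^{y_g}+e^{-y_{g'}})\,e^{-\kappa|y_{g'}|}&\text{if } m=1,\\ \bar\chi_g/\bar\chi_{g'}&\text{if } m=2,\\ \bar\chi_g/\bar\chi_{g'}^{3/2}&\text{if } m\ge3,\end{cases}\qquad\quad A_\varepsilon=\begin{cases}\kappa^{-1}\delta^{P-1/2}&\text{if } m=1,\\ \delta^P\log(3/\varepsilon)&\text{if } m=2,\\ \delta^P&\text{if } m\ge3.\end{cases}$$

**Lemma 8.** *We have $\int\Psi_{\mathsf s}\,e^{-U_{\mathsf s}/(2\varepsilon)}\,d\sigma\le CA_\varepsilon$.*

*Proof.* Let $b\in[\delta,4]$. Use the bound
$$e^{-U_{\mathsf s}/(2\varepsilon)}\le\sum_{k\ge1}e^{-(k-1)^2/2}\,\mathbb 1\{U_{\mathsf s}\le k^2\delta^2\}$$
and apply Lemma 7 to the pairs $(k\delta,kb)$. This gives
$$\int_{\{\bar\chi_{g'}\le b\}}e^{-U_{\mathsf s}/(2\varepsilon)}d\sigma\le C\delta^{P-1}b^m,\qquad\int_{\{\bar\chi_{g'}\le b\}}\bar\chi_g\,e^{-U_{\mathsf s}/(2\varepsilon)}d\sigma\le C\delta^Pb^{m-1}.$$
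Split the integral into the shells $\{b/2<\bar\chi_{g'}\le b\}$, with $b=2^k\delta\le4$ and $k\geq0$.

If $m=1$, then on each shell
$$\Psi_{\mathsf s}\le C(\delta^{-1/2}\bar\chi_g+\delta^{1/2}/b)\,e^{-\kappa|\log(b/\delta^{1/2})|}.$$
The shell therefore contributes at most $C\delta^{P-1/2}e^{-\kappa|\log(b/\delta^{1/2})|}$. It contributes at most $C\delta^P$ if $m=2$, and at most $C\delta^Pb^{m-5/2}$ if $m\ge3$. Summing over the shells gives the result. ∎

#### 4.1.3 The upper bound

Let $T_L$ be the set of base simplices whose three steps use only simplices of $\Lambda_L$. Up to an error $O(N_L/L)$, its cardinality is $N_L/3$ (kagome) or $N_L/2$ (pyrochlore). Define
$$d_g=|y_g|/18\ \text{ if } m=1,\qquad d_g=0\ \text{ if } m=2,\qquad d_g=\tfrac16\log(2/\bar\chi_g)\ \text{ if } m\ge3 .$$
Put $D_L=\sum_{t\in T_L}\sum_jd_{g_j(t)}$, and note that every term is non-negative.

**Proposition 9.** *We have $\log\int e^{D_L-U_L/\varepsilon}d\sigma\le N_L(\lambda\log\varepsilon+C\mathcal E_L(\varepsilon))$.*

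*Proof.* Take $\kappa=1/6$ and fix $j$. By (S), $U_L\ge\frac12\sum_{t\in T_L}U_{(t,j)}$. Integrate out the new spins of the steps $(t,j)$ in order of decreasing height. By (S), the spins integrated at each stage occur in only one of the remaining factors. Lemma 8 then gives
$$\int e^{-U_L/\varepsilon}\prod_{t\in T_L}\Psi_{(t,j)}\,d\sigma\le(CA_\varepsilon)^{|T_L|}.$$
By Hölder's inequality, the same bound holds with $\Psi_{(t,j)}$ replaced by $(\prod_j\Psi_{(t,j)})^{1/3}$. Also $|T_L|\log(CA_\varepsilon)\le N_L(\lambda\log\varepsilon+C\mathcal E_L(\varepsilon))$. It remains to check that
$$\Big(\prod_j\Psi_{(t,j)}\Big)^{1/3}\ge c\exp\Big[\sum_jd_{g_j(t)}\Big].$$
This is immediate for $m\ge2$. For $m=1$, write $y_j=y_{g_j(t)}$. Then
$$\log\Psi_{(t,j)}\ge\max(y_j,-y_{j+1})-\kappa|y_{j+1}|=\tfrac12(y_j-y_{j+1})+\tfrac12|y_j+y_{j+1}|-\kappa|y_{j+1}|.\tag{2}$$
The differences $y_j-y_{j+1}$ sum to zero. The identity $2y_1=(y_1+y_2)-(y_2+y_3)+(y_3+y_1)$ and its cyclic shifts give
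$$\tfrac12\sum_j|y_j+y_{j+1}|\ge\max_j|y_j|\ge\tfrac13\sum_j|y_j| .$$
Hence $\sum_j\log\Psi_{(t,j)}\ge\frac16\sum_j|y_j|$, as required. ∎

#### 4.1.4 The lower bound

For a real vector $\zeta$ indexed by the sites, let $(M\zeta)_t=\sum_{i\in t}\zeta_i$. On the kagome lattice, a *colouring* assigns a cube root of unity $\omega_i$ to each site so that all three roots occur in every triangle. For $n=3$ we use the scaling of [5],
$$S_i=\big((1-\delta\zeta_i^2)^{1/2}\,\omega_i\,e^{\mathrm i\delta\vartheta_i},\ \delta^{1/2}\zeta_i\big)\in\mathbb C\times\mathbb R,\qquad d\sigma(S_i)=\frac{\delta^{3/2}}{4\pi}\,d\vartheta_i\,d\zeta_i.\tag{3}$$

**Proposition 10.** *We have $f(\varepsilon)\ge\lambda\log\varepsilon-C$.*

*Proof.* (a) *The case $m=1$.* By Lemma A.1, the set where all $|\zeta_i|\le1$ and all $|(M\zeta)_t|\le\delta^{1/2}$ has Lebesgue measure at least $(c\delta^{1/2})^{|\Lambda_L|}$. Take $\zeta$ in this set.

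On the kagome lattice, colour the edges by their direction and take $|\vartheta_i|\le1$ in (3). Then $|F_t|\le C\delta$, so $Z_L\ge(c\delta^{3/2})^{N_L}\delta^{|\Lambda_L|/2}$.

On the pyrochlore lattice, let $\omega_i=1$ for two of the four edge directions and $\omega_i=-1$ for the other two. Take $S_i=(\omega_i(1-\delta\zeta_i^2)^{1/2},\delta^{1/2}\zeta_i)$. Again $|F_t|\le C\delta$, so $Z_L\ge(c\delta^{1/2})^{N_L}\delta^{|\Lambda_L|/2}$. In both cases we conclude with $|\Lambda_L|/N_L\to2/q$.

(b) *Kagome, $m\ge2$.* The integral $z=\int e^{-|S_1+S_2+S_3|^2/\varepsilon}d\sigma(S_2,S_3)$ does not depend on $S_1$. Restricting it to $|\langle S_1,S_2\rangle+1/2|\le\delta$ shows that $z\ge c\delta^n$. A horizontal row of $2L$ triangles has partition function $z^{2L}$, as one sees by integrating from one end. If a stack of rows is joined to its mirror image along its top line, the new partition function is at least the square of the old one, by the Cauchy–Schwarz inequality. After $k$ doublings we have a set $\Lambda$ of $2^k$ rows with $Z_\Lambda\ge z^{|\Lambda|}$. Let $L=2^k\to\infty$.

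(c) *Pyrochlore, $m\ge2$.* Partition $\mathbb R^n$ into cubes $Q$ of side $\delta$. Let $p_Q$ be the probability that the sum of two independent uniform spins lies in $Q$. It is also the probability that this sum lies in $-Q$.

We build a random configuration on $\Lambda_L$ along the sweep $j=1$, in order of increasing height. Sites that are not new for a simplex of $\Lambda_L$ receive independent uniform spins. At a simplex $t$, let $Q_t$ be the cube containing the sum of the two old spins. Draw the new pair from $\sigma$, conditioned on its sum lying in $-Q_t$.

This kernel preserves the uniform law of a pair. By induction, the spins that have been drawn and have not yet served as old spins are independent and uniform. So each $Q_t$ has law $(p_Q)$. On its support, the law of the configuration has density $\prod_tp_{Q_t}^{-1}$ with respect to $\sigma$. Its relative entropy is therefore
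$$|\Lambda_L|\sum_Qp_Q\log(1/p_Q)\le|\Lambda_L|\,n\log(C/\delta).$$
Since $|F_t|^2\le n\varepsilon$ almost surely, Jensen's inequality gives $Z_L\ge(c\delta^n)^{|\Lambda_L|}$. ∎

*Proof of Theorem 1.* The upper bound follows from Proposition 9. For the lower bound, pack the lattice with site-disjoint congruent copies of $\Lambda_L$, with at least $1/(N_L(1+C/L))$ copies per site. Discarding all other simplices increases the partition function, and $\log Z_L\le0$. Hence $\log Z_L\ge N_L(1+C/L)f(\varepsilon)$, and Proposition 10 applies. ∎

*Proof of Theorem 2.* Apply (B.2) with $\Phi=D_L$. Proposition 9 and Theorem 1 give $\limsup_L\pi[D_L]/N_L\le C$. By translation invariance, $\pi[d_{g_j(t)}]\le C$ for all $t$ and $j$. This covers every kagome hinge and three of the six hinges of each tetrahedron. The sweeps in the three opposite directions cover the other three in the same way.

For $\varepsilon\le1/2$, the choice $\Phi=U_L/(2\varepsilon)$ gives $\pi[|F_t|^2]\le C\varepsilon\,(f(2\varepsilon)-f(\varepsilon))\le C\varepsilon$. For $\varepsilon>1/2$ this bound is trivial. ∎

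### 4.2 Proof of Theorem 4

From now on the lattice is kagome and $n=3$. By Theorem 1, the function
$$\phi(\varepsilon)=3f(\varepsilon)-\tfrac{11}2\log\delta$$
is bounded. We compare it in both directions with an integral over one large triangle. In the coordinates (3),
$$|F_t|^2/\varepsilon=(M\zeta)_t^2/\delta+Q_t+o(1),\qquad Q_t=\Big|\sum_{i\in t}\omega_i(\mathrm i\vartheta_i-\zeta_i^2/2)\Big|^2,\tag{4}$$
as $\delta\to0$, uniformly for bounded $(\vartheta,\zeta)$. The terms $Q_t$ underlie the effective quartic Hamiltonian studied in [11].

A *tile* is a congruent copy of $\Lambda_\ell$, with $\ell\ge2$. It has $\ell^2$ triangles, a set $\partial$ of $3\ell$ boundary sites, and a set $I$ of $3\ell(\ell-1)/2$ interior sites. Its *frame* consists of the $O(\ell)$ triangles with a vertex on the boundary, and is connected through shared sites. Giving signs to the triangles according to their orientation, we have
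$$\sum_t\pm(M\zeta)_t=\sum_{i\in\partial}\zeta_i.\tag{5}$$

Let $K\ge R\ge2$. A configuration on the tile is *tame* if:

- it has the form (3) for some colouring, with all $|\vartheta_i|,|\zeta_i|\le K$;
- $|\vartheta_i|,|\zeta_i|\le R$ at the sites of the frame;
- $|F_t|\le R\delta$ for all $t$.

For small $\delta$, a tame configuration determines its colouring and its coordinates. By (5), it satisfies
$$|(M\zeta)_t|\le R\delta^{1/2},\qquad\Big|\sum_{i\in\partial}\zeta_i\Big|\le\ell^2R\delta^{1/2}.\tag{6}$$
Let $a=(3|I|+\ell^2-1)/2$, and note that
$$2a+9\ell/2+1=11\ell^2/2.\tag{7}$$
Define
$$\Gamma(\delta)=\delta^{-a}\sup_{S_\partial}\int\mathbb 1_{\rm tame}\,e^{-U_\ell/\varepsilon}\,d\sigma(S_I),\qquad\Gamma_{\ell,R,K}=\limsup_{\delta\to0}\Gamma(\delta).$$

#### 4.2.1 From one tile to the lattice

**Proposition 11.** *For all $\ell\ge2$ and $K\ge R\ge2$,*
$$\ell^2\liminf_{\varepsilon\to0}\phi(\varepsilon)\ge2\log\Gamma_{\ell,R,K}-C\ell\log(\ell R).$$

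*Proof.* Consider two temperatures $\varepsilon=\delta^2$ and $\varepsilon'=\delta'^2$, with $\Gamma(\delta)>0$. Both are small in terms of $\ell,R,K$, but their ratio is arbitrary. Here $o(1)$ refers to $\max(\delta,\delta')\to0$.

Choose boundary spins at temperature $\varepsilon$ that realize at least half of the supremum in $\Gamma(\delta)$. Let $(\omega,\vartheta,\zeta)_\partial$ be their coordinates. By (6), changing one entry of $\zeta_\partial$ by $o(1)$ gives a vector $\zeta^\circ$ with zero sum. Put $\eta=\ell^{-2}R^{-3}$. Boundary data at temperature $\varepsilon'$ are *admissible* if they have the same colours and
$$\|\vartheta'_\partial-\vartheta_\partial\|_\infty\le\eta,\qquad\|\zeta'_\partial-\zeta^\circ\|_\infty\le\eta,\qquad\Big|\sum_{i\in\partial}\zeta'_i\Big|\le\delta'^{1/2}.$$

(a) We first show that admissible data satisfy
$$\int e^{-U_\ell/\varepsilon'}\,d\sigma(S_I)\ge c\,\Gamma(\delta)\,\delta'^a.\tag{8}$$
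Write $\zeta'_\partial-\zeta_\partial=h+h'$, where $h$ has zero sum, $\|h\|_\infty\le2\eta$ and $h'=o(1)$. Extend $h'$ by zero. By Lemma A.2 applied to the adjacency graph of the frame, $h$ has an extension with $Mh=0$ and $\|h\|_\infty\le C\ell\eta$. This extension is supported on $\partial$ and on the sites shared by two frame triangles.

Let $\Pi$ be the orthogonal projection onto the hyperplane $V=\{z:\sum_t\pm z_t=0\}$, which has dimension $\ell^2-1$. By (5) and Lemma A.2, $M$ maps $\mathbb R^I$ onto $V$. Fix a linear right inverse $M^+:V\to\mathbb R^I$, and let $\mu=(\delta'/\delta)^{1/2}$. Given a tame configuration with the chosen boundary spins, keep its interior colours and its coordinates $\vartheta_I$, and set
$$\zeta'=\zeta+h+h'+M^+\Pi\big((\mu-1)M\zeta-Mh'\big).$$
This defines a configuration at temperature $\varepsilon'$ with the prescribed boundary data.

The map $\zeta_I\mapsto\zeta'_I$ is affine, with linear part $\mathrm{Id}+(\mu-1)M^+M$. Since $M^+M$ is a projection of rank $\ell^2-1$, its determinant is $\mu^{\ell^2-1}$. By (3), the map on interior spins is injective and multiplies $\sigma$ by $(\delta'/\delta)^a$.

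We have $\Pi M\zeta'=\mu\,\Pi M\zeta$, and $|(\mathrm{Id}-\Pi)M\zeta'|\le\delta'^{1/2}$ by (5). Hence
$$|M\zeta'|^2/\delta'\le|M\zeta|^2/\delta+1.$$
By (6), $\zeta'-\zeta=h+o(1)$. Thus $Q_t$ changes by at most $CR^3\ell\eta+o(1)$ on the frame, and by $o(1)$ elsewhere. By (4) and the choice of $\eta$, the energy divided by the temperature increases by at most $C$. This proves (8).

(b) Cut $\Lambda_{k\ell}$ into $k^2$ tiles. Label their corners with three labels so that each tile sees all three, and identify every tile with $\Lambda_\ell$ by matching labels. Adjacent tiles are then mirror images of each other. The data $(\omega_\partial,\vartheta_\partial,\zeta^\circ)$ therefore extend consistently to the $n_k=3\ell k^2/2+O(\ell k)$ sites on the sides of the tiles.

Apply Lemma A.1 to $\zeta'-\zeta^\circ$, with one linear form per tile. The spins at these $n_k$ sites are admissible for every tile on a set of measure at least
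$$(c\eta^2\delta'^{3/2})^{n_k}\,(c\,\delta'^{1/2}/\ell)^{k^2}.$$
Given these spins, the integrals over the interiors of the tiles factorize and satisfy (8). Letting $k\to\infty$ and using (7), we get
$$\ell^2\phi(\varepsilon')\ge2\log\Gamma(\delta)-C\ell\log(\ell R).$$
This holds for all small $\delta$ and $\delta'$, which proves the proposition. ∎

#### 4.2.2 From the lattice to one tile

**Proposition 12.** *For every small enough $\tau>0$, there are arbitrarily large $\ell$, and $K\ge R=e^{3\tau\ell}$, such that*
$$2\log\Gamma_{\ell,R,K}\ge\ell^2\big(\limsup_{\varepsilon\to0}\phi(\varepsilon)-C\tau\big).$$

*Proof.* Let $\varepsilon\to0$ along a sequence realizing the upper limit. For each $\varepsilon$, choose $\pi\in\mathscr G_\varepsilon$ that is also invariant under the rotations of order three. Then $y_i$ has the same law at every site. By Theorem 2, after passing to a subsequence, the law of $|y_i|$ converges to a law $\nu$ with finite mean.

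(a) *Good blocks.* A *block* consists of the $\ell^2$ steps $(t(x),1)$ with $x=ie_1+je_2$ and $0\le i,j<\ell$. The triangles $t(x),t'(x)$ form a rhombus $\mathsf B$, which is the union of two tiles. Let $\mathsf B^+$ be $\mathsf B$ together with the $\ell$ triangles $t'(ie_1-e_2)$. The sites of $\mathsf B^+$ that are new in no step of the block are the old sites of the block. A site is *inner* if both of its triangles are in $\mathsf B^+$. The hinges of all the steps of the block are inner.

Let $\mathsf G$ be the event that:

- $|F_t|\le e^{\tau\ell}\delta$ for all $t\in\mathsf B^+$;
- $|y_i|\le\tau\ell$ at the inner sites of the two frames;
- $|y_i|\le K_0$ at all inner sites.

Choose $J\ge1$ with $\int(y-J)_+\,d\nu\le\tau$, and put $\rho=\tau/(J+\log(1/\tau))$. By Theorem 2,
$$\limsup_{\varepsilon\to0}\pi(\mathsf G^{\rm c})\le C\ell^2e^{-2\tau\ell}+C\ell\,\nu([\tau\ell,\infty))+C\ell^2/K_0.$$
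Since $\nu$ has finite mean, the middle term tends to zero as $\ell\to\infty$. We take $\ell\ge1/\tau$ large, and then $K_0$ large, so that $\pi(\mathsf G^{\rm c})\le\rho$ for small $\varepsilon$.

(b) *The integral over a good block.* Let
$$X=\delta^{-11\ell^2/2}\sup_{\rm old\ spins}\int\mathbb 1_{\mathsf G}\,e^{-U_{\mathsf B}/\varepsilon}\,d\sigma(\text{new spins}).$$
Rotate spin space, depending only on the old spins, so that two spins of $t'(-e_2)$ are horizontal and one of them equals $(1,0)$. Apply Lemma A.3 to chains starting at $t'(-e_2)$. For chains within the frames take $A=e^{\tau\ell}$, and for all other chains take $A=\max(e^{\tau\ell},e^{K_0})$. For large $\ell$ and small $\delta$, this shows that both tiles are tame on $\mathsf G$, with $R=e^{3\tau\ell}$ and some $K$ independent of $\delta$.

Besides the interiors of the two tiles, the block has $3\ell$ new sites. They form the common side of the tiles and one further side of each tile. By (6), one coordinate $\zeta_i$ on each further side is confined, given the others, to an interval of length $2\ell^2R\delta^{1/2}$. So these $3\ell$ spins range over a set of measure at most $(\ell R)^{C\ell}\delta^{9\ell/2+1}$. By (7), for large $\ell$,
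$$X\le e^{C\tau\ell^2}\,\Gamma(\delta)^2.\tag{9}$$

(c) *Twisting the bad blocks.* Take $\kappa=\tau$ in the definition of $\Psi_{\mathsf s}$. With a sum over the steps of the block, define
$$\Phi=\mathbb 1_{\mathsf G^{\rm c}}\Big\{U_{\mathsf B}/\varepsilon+\sum_{\mathsf s}\big(\log\Psi_{\mathsf s}-U_{\mathsf s}/(2\varepsilon)\big)-\ell^2\log(C_1/\tau)\Big\}.$$
Apply Lemma 8 step by step. If the absolute constant $C_1$ is large enough, then for all old spins
$$\int e^{\Phi-U_{\mathsf B}/\varepsilon}\,d\sigma(\text{new spins})\le\delta^{11\ell^2/2}\big(X+e^{\ell^2(\inf\phi-2)}\big).$$
Fill $\Lambda_L$ with translates of the block, discarding a boundary layer. Integrate the blocks in order of decreasing height of their corners, as in Proposition 9. Apply (B.2) to the sum of the translates of $\Phi$ and let $L\to\infty$. This gives
$$\ell^2\phi(\varepsilon)+\pi[\Phi]\le\log\big(X+e^{\ell^2(\inf\phi-2)}\big).\tag{10}$$

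(d) *The cost of the twist.* We have $\sum_{\mathsf s}U_{\mathsf s}\le2U_{\mathsf B}+U_{\mathsf B^+\setminus\mathsf B}$. Let $w,v$ denote the hinges of $\mathsf s$. By (2) and Theorem 2,
$$-\pi[\Phi]\le C\ell+C\tau\ell^2+\rho\,\ell^2\log(C_1/\tau)+\tfrac12\sum_{\mathsf s}\pi[\mathbb 1_{\mathsf G^{\rm c}}(y_v-y_w)].$$
Let $\hat y$ be $y$ truncated at $\pm K_0$. The variables $y_v-y_w$ and $\hat y_v-\hat y_w$ both have mean zero, and they agree on $\mathsf G$. Therefore, for small $\varepsilon$,
$$\pi[\mathbb 1_{\mathsf G^{\rm c}}(y_v-y_w)]=\pi[\mathbb 1_{\mathsf G^{\rm c}}(\hat y_v-\hat y_w)]\le2J\rho+2\pi[(|\hat y_v|-J)_+]\le6\tau.$$
Thus $\pi[\Phi]\ge-C\tau\ell^2$. If $C\tau\le1$, then (10) gives $X\ge\frac12e^{\ell^2(\phi(\varepsilon)-C\tau)}$. Together with (9), this proves the proposition. ∎

*Proof of Theorem 4.* Propositions 11 and 12 give
$$\liminf_{\varepsilon\to0}\phi\ge\limsup_{\varepsilon\to0}\phi-C\tau-C\ell^{-1}\log\ell$$
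for arbitrarily large $\ell$. Let $\ell\to\infty$, and then $\tau\to0$. ∎

## A Technical results for Section 4

**Lemma A.1.** *Consider $k$ linear forms on $\mathbb R^N$, each a sum of at most $d$ coordinates, and let $\eta,\rho>0$. The subset of $[-\eta,\eta]^N$ on which all the forms have modulus at most $\rho$ has volume at least $\eta^N(1+d\eta/\rho)^{-k}$.*

*Proof.* Cover the range of each form on $[0,\eta]^N$ by at most $1+d\eta/\rho$ intervals of length $\rho$. This divides the cube into at most $(1+d\eta/\rho)^k$ classes. Take a class of largest volume and subtract one of its points from it. ∎

**Lemma A.2.** *Let $z$ be a function on the vertices of a finite connected bipartite graph, with equal sums over the two classes. Then there is a function on the edges, bounded by $\sum_t|z_t|$, whose sum over the edges at each vertex $t$ is $z_t$.*

*Proof.* Take a spanning tree and give the value zero to all other edges. Give the edge at a leaf $t$ the value $z_t$, subtract $z_t$ from the value at its neighbour, and delete the leaf. This preserves the hypothesis and does not increase $\sum|z_t|$, so we conclude by induction. ∎

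**Lemma A.3.** *Let $n=3$ and $A\ge1$. Let $t_1,\dots,t_D$ be kagome triangles, consecutive ones sharing a site. Assume that $|F_{t_k}|\le A\delta$ for all $k$, and that $\chi\le A\delta^{1/2}$ at the shared sites. Assume also that two spins of $t_1$ lie in $\mathbb C\times\{0\}$ and that one of them equals $(1,0)$. If $\delta$ is small in terms of $A$ and $D$, then the spins of the chain have the form (3) for a colouring, with $|\zeta_i|\le CAD$ and $|\vartheta_i|\le CA^2D^3$.*

*Proof.* By (1), the cross products of the pairs of spins in one triangle have norm at least $1/2$. They agree up to sign and an error $A\delta$. For two consecutive triangles sharing the site $i$, with $j$ in one and $k$ in the other,
$$|(S_i\times S_j)\times(S_i\times S_k)|=|\det(S_i,S_j,S_k)|\le A\delta^{1/2}.$$
The normal line therefore turns by at most $CA\delta^{1/2}$ from one triangle to the next. So all vertical components are at most $CAD\delta^{1/2}$.

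By (1) again, the azimuths of any two spins of a triangle differ by $\pm2\pi/3+O(A^2D^2\delta)$ modulo $2\pi$. Add these errors along the chain, and let $\omega_i$ be the cube root of unity nearest to $S_i$. ∎

## B Basics on the coarea formula and Gibbs states

Let $\mathsf M$ be a compact Riemannian manifold of dimension $d$, and let $G:\mathsf M\to\mathbb R^k$ be smooth, with $k\le d$. Put $\mathrm JG=\det(\mathrm DG\,\mathrm DG^\top)^{1/2}$, and let $\mathcal H^j$ be the $j$-dimensional Hausdorff measure. The coarea formula [4, Section 3.2] states that, for every Borel set $\Omega\subset\mathsf M$,
$$\int_\Omega\mathrm JG\,d\mathcal H^d=\int_{\mathbb R^k}\mathcal H^{d-k}(\Omega\cap G^{-1}(z))\,dz.\tag{B.1}$$

A Gibbs state is a law on infinite configurations under which the spins of any finite set, given all the others, have a density with respect to $\sigma$ proportional to $\exp[-\sum_t|F_t|^2/\varepsilon]$. The sum runs over the simplices meeting that set. We use the following standard facts about bounded continuous interactions of finite range with compact spin space [8, 12]. The pressure exists, and it is the same along all sequences of sets whose ratio of boundary to volume tends to zero. The set $\mathscr G_\varepsilon$ is non-empty, convex and preserved by the lattice symmetries.

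Only $O(N_L/L)$ simplices outside $\Lambda_L$ meet its sites. Hence the marginal of a Gibbs state $\pi$ on these sites has density at most $\exp[CN_L/(L\varepsilon)]$ with respect to $Z_L^{-1}e^{-U_L/\varepsilon}\sigma$. By Jensen's inequality, every bounded measurable function $\Phi$ of these spins satisfies
$$\pi[\Phi]\le\log\int e^{\Phi-U_L/\varepsilon}\,d\sigma-\log Z_L(\varepsilon)+\frac{CN_L}{L\varepsilon}.\tag{B.2}$$
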